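\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,bm,a4wide}
\numberwithin{equation}{subsection}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ht}{\tilde H}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\bmu}{{\bm\mu}}
\newcommand{\bnu}{{\bm\nu}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
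\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Adjoint $L$-functions and character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the polynomials of Hausel, Letellier and Rodriguez-Villegas, with their Frobenius parameters, are exact first moments of adjoint $L$-functions of $\ell$-adic local systems on a curve over a finite field. The identity holds in every rank and genus, and has the shape of an Atiyah--Bott fixed point formula for Frobenius. The count of local systems is its value at one point.
\end{abstract}

\section{Introduction}

Fix integers $g\geq0$ and $k\geq1$, and variables $z,w$ and $u=(u_1,\ldots,u_g)$. To a partition $\lambda$, whose cells $s$ have arm and leg lengths $a(s)$ and $l(s)$, attach
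\[
\cH_\lambda(u;z,w):=\prod_{s\in\lambda}
\frac{\prod_{i=1}^g(z^{2a(s)+1}-u_iw^{2l(s)+1})(z^{2a(s)+1}-u_i^{-1}w^{2l(s)+1})}
{(z^{2a(s)+2}-w^{2l(s)})(z^{2a(s)}-w^{2l(s)+2})}.
\]
Write $\Ht_\lambda$ for the modified Macdonald polynomial with parameters $(z^2,w^2)$, and set
\begin{gather*}
\Omega:=\sum_\lambda\cH_\lambda(u;z,w)\,\Ht_\lambda[X_1]\cdots\Ht_\lambda[X_k],\\
(z^2-1)(1-w^2)\Log\Omega=:\sum_{\bmu}\HH_\bmu(u;z,w)\,m_{\mu^1}[X_1]\cdots m_{\mu^k}[X_k].
\end{gather*}
Here $\bmu=(\mu^1,\ldots,\mu^k)$ is a tuple of partitions of a common size $n\geq1$.

At $u=(1,\ldots,1)$ these functions were introduced in \cite{HRV,HLRV}, as a conjectural formula for the mixed Hodge polynomial of a generic character variety of dimension
\[
d:=(2g-2+k)n^2-\sum_{i,j}(\mu^i_j)^2+2.
\]
The variables $u_i$ were added by Mozgovoy \cite{Mo} and by Carlsson and Rodriguez Villegas \cite{CRV}, to stand for Frobenius eigenvalues of a curve over $\F_q$. Mellit proved that $\HH_\bmu$ is a polynomial \cite{Me1}. Building on \cite{Sch,MS}, he also proved that its value at $z=1$, $w=\sqrt q$ counts stable parabolic Higgs bundles, up to a power of $q$ \cite{Me2,Me3}. That count sees only the specialization $z=1$. In this paper we give an arithmetic meaning to the whole polynomial.

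Let $C$ be a smooth, projective, geometrically connected curve of genus $g$ over $\F_q$, with zeta function
\[
\zeta_C(T)=\frac{P_C(T)}{(1-T)(1-qT)},\qquad P_C(T)=\prod_{i=1}^g(1-\alpha_iT)(1-q\alpha_i^{-1}T).
\]
Choose distinct points $v_1,\ldots,v_k\in C(\F_q)$, and let $\iota:\bar U\to\bar C$ be the inclusion of their complement over $\bar\F_q$. Fix a prime $\ell\nmid q$ and identify $\bar\Q_\ell$ with $\mathbb C$.

For each $i$ choose distinct characters $\eta_{i1},\eta_{i2},\ldots$ of $\F_q^\times$, one for each part of $\mu^i$. Class field theory turns them into tame characters of the inertia group at $v_i$. We assume that they are \emph{generic}: if $0\leq\nu^i_j\leq\mu^i_j$ and the sum $n'=\sum_j\nu^i_j$ is the same for all $i$, then
\[
\prod_{i,j}\eta_{ij}^{\nu^i_j}=1\quad\Longleftrightarrow\quad n'\in\{0,n\}.
\]
The twisted character varieties of \cite{HRV} correspond to $k=1$, $\mu^1=(n)$ and a character of order $n$.

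Let $\cL$ be the set of isomorphism classes of $\bar\Q_\ell$-local systems $\sigma$ on $\bar U$ that are fixed by Frobenius pullback, and on which inertia at $v_i$ acts by $\bigoplus_j\eta_{ij}^{\oplus\mu^i_j}$. The set $\cL$ is finite and its members are irreducible. The geometric Frobenius acts canonically on the $d$-dimensional space
\[
H^1_\sigma:=H^1(\bar C,\iota_*\End\sigma),\qquad\text{and we put}\qquad P_\sigma(T):=\det(1-T\,\Fr\mid H^1_\sigma).
\]
We have $P_\sigma(T)=P_C(T)L(T,\Ad\sigma)$, where $\Ad\sigma$ is the traceless part of $\End\sigma$. Our main result is the following identity (see \S\ref{sec:proof} for the proof).

\begin{theorem}\label{main}
Under the substitution
\begin{equation}\label{spec}
z=T^{-1/2},\qquad w=(qT)^{1/2},\qquad u_i=\alpha_i/\sqrt q,
\end{equation}
we have
\begin{equation}\label{maineq}
\sum_{\sigma\in\cL}\frac{\det(1-T\,\Fr\mid H^1_\sigma)}{\det(1-\Fr\mid H^1_\sigma)}=T^{d/2}\,\HH_\bmu(u;z,w).
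\end{equation}
\end{theorem}

With $T=q^{-s}$, the summand is $L(s,\Ad\sigma)/L(1,\Ad\sigma)$ up to a factor that depends only on $C$. The functional equation $T\mapsto1/(qT)$ exchanges $z$ and $w$. It is therefore the same symmetry as the curious Poincar\'e duality of \cite{HRV,HLRV}.

Following Drinfeld \cite{Dr}, Deligne \cite{De2} proposed to view $|\cL|$ as the number of fixed points of Frobenius on a moduli space of local systems, and conjectured that it behaves like a Lefschetz number. The tangent space at $\sigma$ would be $H^1_\sigma$. The left side of \eqref{maineq} is then the fixed point side of the Atiyah--Bott formula \cite{AB} for the bundles of differential forms of all degrees. This picture is only an analogy, but the strengthening of Deligne's prediction that it suggests is true. Let $\cL_m$ be defined like $\cL$, using the $m$-th power of Frobenius.

\begin{corollary}\label{lefschetz}
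For $0\leq p\leq d$ there is a Laurent polynomial $f_p$ with integer coefficients, depending only on $g$, $\bmu$ and $p$, such that for all $m\geq1$
\[
\sum_{\sigma\in\cL_m}\frac{\Tr(\Fr^m\mid\bigwedge^pH^1_\sigma)}{\det(1-\Fr^m\mid H^1_\sigma)}=f_p(q^m,\alpha_1^m,\ldots,\alpha_g^m).
\]
\end{corollary}

For a second application put $D=d-2g$, and write $L(y/\sqrt q,\Ad\sigma)=\det(1-y\Theta_\sigma)$ with $\Theta_\sigma\in\mathrm{USp}(D)$. The family $\cL$ does not come with a parameter variety, so Deligne's equidistribution theorem does not apply to it. Its first moment is nevertheless the symplectic one predicted by the philosophy of Katz and Sarnak \cite{KS}.

\begin{corollary}\label{moment}
Let $g\geq2$. Then $\sum_{\sigma\in\cL}P_\sigma(1)^{-1}=1$, and for $|y|\leq1$
\[
\frac1{|\cL|}\sum_{\sigma\in\cL}\det(1-y\Theta_\sigma)=\int_{\mathrm{USp}(D)}\det(1-y\Theta)\,d\Theta+O(q^{-1/2}).
\]
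In particular the central value $L(q^{-1/2},\Ad\sigma)$ has mean $D/2+1+O(q^{-1/2})$. It is nonzero for a proportion at least $(D/2+1)2^{-D}+O(q^{-1/2})$ of the family. The implied constants depend only on $g$ and $\bmu$.
\end{corollary}

\begin{remark}
At $T=1$ the theorem says that $|\cL|=\HH_\bmu(u;1,\sqrt q)$. This case is known: it follows from a theorem of Arinkin \cite[Th\'eor\`eme 3.5]{De2} and from \cite{Me2}. For further counts see the work of Yu \cite{Yu1,Yu2}. Averages of adjoint $L$-functions occur in the trace formula of Jacquet and Zagier \cite{JZ} for $\GL_2$, which is made explicit for Hilbert modular forms in \cite{ST}. A coarse version for $\GL_n$ is due to Yang \cite{Ya}. Theorem~\ref{main} evaluates a trace formula of this kind in closed form for every $n$. We neither use nor prove the conjecture on mixed Hodge polynomials.
\end{remark}

Two examples show what the identity looks like. For $q$ odd, $k=1$ and $\mu^1=(2)$, formula \eqref{hook} below turns it into
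\[
\sum_{\sigma\in\cL}\frac{L(T,\Ad\sigma)}{P_\sigma(1)}=\zeta_C(T^2)+T^{2g-2}\Big(\zeta_C(qT^2)-\frac{\zeta_C(T)+\zeta_C(-T)}2\Big).
\]
For $g=0$, $k=4$ and all $\mu^i=(1,1)$, we have $\HH_\bmu=z^2+4+w^2$ and $P_\sigma=1-a_\sigma T+qT^2$. The theorem says that there are $q+5$ local systems and that $\sum_\sigma(q+1-a_\sigma)^{-1}=1$.

The link between the two sides of \eqref{maineq} is the \emph{Brill--Noether series}
\[
Z_\bmu(T):=\sum_E\frac{q^{h^0(E)}-1}{q-1}\,T^{\chi(E)}.
\]
The sum runs over absolutely indecomposable bundles $E$ on $C$ with a flag of type $\mu^i$ at each $v_i$. By Arinkin's theorem, those of a given degree index a basis of a space of cusp forms. Thus $Z_\bmu$ is a generating series of traces, and we compute its spectral expansion by the Rankin--Selberg method. Its geometric evaluation is as follows.

\begin{theorem}\label{BN}
For every $\bmu$, under the substitution \eqref{spec},
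\[
Z_\bmu(T)=\frac{T\,\HH_\bmu(u;z,w)}{(1-T)(1-qT)}.
\]
\end{theorem}

This is a version over finite fields of the prediction of \cite{CDP,CDDP} that $\Omega$ counts stable pairs on a local curve. The analogous series for semistable bundles is computed in \cite{MR}. In the proof we pass to nilpotent endomorphisms as in \cite{Sch,MS}, and we borrow from \cite{Me2} the idea of recognizing Macdonald polynomials on the projective line. The recognition uses the pair of pants and the operator $D_0$, both of which play a role in \cite{CRV}.

\section{Preliminaries on symmetric functions and parabolic bundles}

\subsection{Symmetric functions}

We write $\lambda'$ for the conjugate partition, $h(s)=a(s)+l(s)+1$ for the hook length, and $n(\lambda)=\sum_i(i-1)\lambda_i$. The Adams operation $\psi_m$ raises every variable, including $u_i,z,w$, to the $m$-th power. Then $\Exp f=\exp\sum_m\psi_m(f)/m$, and $\Log$ is the inverse of $\Exp$.

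Under \eqref{spec} we have
\begin{gather}
M:=(z^2-1)(1-w^2)=\frac{(1-T)(1-qT)}T,\notag\\
\cH_\nu=T^{(1-g)(2n(\nu')+|\nu|)}\prod_{s\in\nu}\zeta_C\big(q^{l(s)}T^{h(s)}\big).\label{hook}
\end{gather}
To check \eqref{hook}, take $z^{2a+1}$ out of each factor of the numerator and $z^{4a+2}$ out of the denominator, and use $w^{2l}z^{-2a-2}=q^lT^h$.

The following facts on Macdonald polynomials can be found in \cite{GHT,Mac}. They are normalized by $\Ht_\nu[1]=1$. Writing $\cH^0_\nu$ for $\cH_\nu$ in genus zero, the Cauchy identity is
\begin{equation}\label{cauchy}
\sum_\nu\cH^0_\nu\,\Ht_\nu[X]\Ht_\nu[Y]=\Exp(XY/M).
\end{equation}
The operator $D_0f=[y^0]\,f[X-M/y]\Exp(-yX)$ acts on $\Ht_\nu$ by the scalar $1+MB_\nu$, where $B_\nu=\sum_{(i,j)\in\nu}z^{2j-2}w^{2i-2}$. Applying $D_0$ to \eqref{cauchy} gives
\begin{equation}\label{pants}
\sum_\nu\cH^0_\nu B_\nu\,\Ht_\nu[X]\Ht_\nu[Y]=\Exp(XY/M)\,\frac1M\sum_{m\geq1}e_m[X]e_m[Y].
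\end{equation}

The $B_\nu$ remain distinct after the substitution \eqref{spec}. Indeed they become $\sum q^{i-1}T^{i-j}$, and the coefficients of this Laurent polynomial determine the lengths of the diagonals of $\nu$.

Finally, $\Ht_\nu$ is a polynomial in $z^2,w^2$ of degree $n(\nu')$ in $z^2$. At $w=0$ it is the modified Hall--Littlewood polynomial of $\nu'$, whose top coefficient is $s_{\nu'}$. Hence under \eqref{spec}
\begin{equation}\label{lead}
\Ht_\nu=T^{-n(\nu')}\big(s_{\nu'}+O(T)\big).
\end{equation}

\subsection{Parabolic bundles}\label{sec:par}

Fix $n$ and an integer $r\geq\max(n,2)$. Let $F$ be the function field of $C$. At a closed point $v$ we have the completed local ring $O_v\subset F_v$, a uniformizer $\varpi$, and $q_v=q^{\deg v}$.

A \emph{lattice chain} in an $F_v$-vector space is a weakly increasing sequence of lattices $(V^j)_{j\in\Z}$ with $V^{j+r}=\varpi^{-1}V^j$. A \emph{parabolic bundle} is a vector bundle $E$ together with a lattice chain $E_i^\bullet$ at each $v_i$, such that $E_i^0=E\otimes O_{v_i}$. Equivalently, the fiber at each $v_i$ carries a flag with $r$ steps, some of which may be trivial. Morphisms preserve the chains, and a sequence is exact if it is exact on every lattice.

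The \emph{type} of $E$ is the array $\bnu$ with $\nu^i_j=\dim E_i^j/E_i^{j-1}$ for $1\leq j\leq r$. We take $X_i=(x_{i1},\ldots,x_{ir})$ and put
\[
\wt(E)=T^{\chi(E)}x^\bnu,\qquad x^\bnu=\prod_{i,j}x_{ij}^{\nu^i_j}.
\]
The symbols $\chi$ and $h^0$, and all slopes, refer to the underlying bundle. The weight is multiplicative in short exact sequences. We give $\cO$ the chains $\varpi^{-\lfloor j/r\rfloor}O_{v_i}$, so that $\Hom(\cO,E)=H^0(E)$.

Let $E\omega$ be the parabolic bundle obtained from $E$ by replacing each $E_i^j$ by $E_i^{j+r-1}$ and then tensoring with $K_C$. This operation is invertible. Serre duality for parabolic bundles \cite{Yo,Me2} is a functorial isomorphism
\begin{equation}\label{serre}
\Ext^1(B,A)^*\cong\Hom(A,B\omega).
\end{equation}

Put $\kappa=2g+k$. If two consecutive Harder--Narasimhan slopes of $E$ differ by more than $\kappa$, then \eqref{serre} shows that $E$ splits as a parabolic bundle. So the slopes of an indecomposable of rank at most $n$ lie in an interval of length $n\kappa$. It follows that there are finitely many indecomposables of each type and degree. They satisfy $h^0=0$ when $\chi\ll0$, and $h^0=\chi$ when $\chi\gg0$. In particular $Z_\bnu(T)$ is a Laurent series for every type $\bnu$.

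\section{The Brill--Noether series}

In this section all series lie in $\Q((T))[x_{ij}]$ and are taken modulo terms of rank greater than $n$.

\subsection{Nilpotent endomorphisms}

A \emph{pair} is a parabolic bundle with a nilpotent endomorphism $\theta$. We write $\Hom_\theta$ and $\Aut_\theta$ for morphisms and automorphisms of pairs.

Let $\cT_N$ be the class of parabolic bundles all of whose Harder--Narasimhan slopes are at least $-N$. It is closed under extensions, and it contains the target of any generically surjective map whose source it contains. For a pair $A$ define
\[
S_N(A):=\sum_{(E,\theta),\ E\in\cT_N}\frac{|\Hom_\theta(A,E)|}{|\Aut_\theta E|}\,\wt(E).
\]
Let $R=\cO[\theta]/\theta^n$. Then $\Hom_\theta(R,E)=H^0(E)$ whenever $E$ has rank at most $n$. Fix $N\geq n\kappa$ and put
\[
\Omega_C:=S_N(R)/S_N(0).
\]

\begin{lemma}\label{KSlemma}
Let $Z^{(m)}_\bnu$ be the Brill--Noether series of $C\otimes\F_{q^m}$. Then
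\[
\log\Omega_C=\sum_{m\geq1}\frac1m\sum_\bnu Z^{(m)}_\bnu(T^m)\,x^{m\bnu}.
\]
\end{lemma}

\begin{proof}
Write $E=\bigoplus E_a^{\oplus n_a}$ with the $E_a$ indecomposable and pairwise non-isomorphic, and let $\F_{Q_a}$ be the residue field of $\End E_a$. There are $Q^{b^2-b}$ nilpotent $b\times b$ matrices over $\F_Q$. So the number of nilpotent endomorphisms of $E$, divided by $|\Aut E|$, is $\prod_aQ_a^{n_a^2-n_a}/|\GL_{n_a}(\F_{Q_a})|$. Euler's identity gives
\[
\sum_{b\geq0}\frac{Q^{b^2-b}}{|\GL_b(\F_Q)|}\,y^b=\exp\sum_{b\geq1}\frac{y^b}{b(Q^b-1)}.
\]
Both $\wt(E)$ and $q^{h^0(E)}$ are multiplicative in direct sums. Hence
\[
\log\Omega_C=\sum_{E_a\in\cT_N}\ \sum_{b\geq1}\frac{(q^{b\,h^0(E_a)}-1)\wt(E_a)^b}{b(Q_a^b-1)}.
\]
Every indecomposable of rank at most $n$ with $h^0>0$ lies in $\cT_N$, so the condition $E_a\in\cT_N$ may be dropped.

An indecomposable with $Q_a=q^e$ splits over $\bar\F_q$ into a Frobenius orbit of $e$ indecomposables, and every orbit arises in this way exactly once. The absolutely indecomposable objects over $\F_{q^m}$ are those whose orbit length divides $m$. Collecting the terms with $eb=m$ proves the formula.
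\end{proof}

\begin{lemma}\label{recursion}
If $A\in\cT_N$ is a pair, then
\[
S_N(A)=S_N(0)+\sum_{A\to A'}\wt(A')\,S_N(A'\omega^{-1}).
\]
The sum is over isomorphism classes of generically surjective maps from $A$ to a nonzero pair $A'$.
\end{lemma}

\begin{proof}
The zero map contributes $S_N(0)$. Given a nonzero map $A\to E$, let $A'\subset E$ be the saturation of its image, with the induced lattice chains. We obtain a generically surjective map $A\to A'$, which has no nontrivial automorphisms, and an extension of pairs
\[
0\to A'\to E\to B\to0.
\]
These data determine the original map. Since $A'\in\cT_N$, we have $E\in\cT_N$ if and only if $B\in\cT_N$.

Now fix the pairs $A'$ and $B$. A class $\xi\in\Ext^1(B,A')$ carries an endomorphism inducing $\theta_{A'}$ and $\theta_B$ exactly when $\theta_{A'}\xi=\xi\theta_B$. In that case such endomorphisms form a torsor under $\Hom(B,A')$, which is also the automorphism group of the extension. The number of extensions of pairs, weighted by automorphisms, is therefore the size of the kernel of $\xi\mapsto\theta_{A'}\xi-\xi\theta_B$.

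An endomorphism of a finite vector space and its transpose have kernels of the same size. By \eqref{serre} this size is
\[
|\Hom_\theta(A',B\omega)|=|\Hom_\theta(A'\omega^{-1},B)|.
\]
Summing over $B$ gives $\wt(A')S_N(A'\omega^{-1})$.
\end{proof}

\subsection{An Euler product}

Let $O=\F_q[[\varpi]]$ and $R_a=O[\theta]/\theta^a$. A \emph{tower} of shape $\lambda$ is a sequence of $\theta$-stable lattices $V_i\subset R_{\lambda_i}[1/\varpi]$, one for each part of $\lambda$, such that $1\in V_1$ and the natural projection maps $V_i$ into $V_{i+1}$. Necessarily $V_i\supset R_{\lambda_i}$. Writing $[\ :\ ]$ for the relative length of two lattices, put
\[
\tau_\lambda(q,T):=\sum_{\text{towers}}T^{\sum_i[V_i:R_{\lambda_i}]}\in1+T\Z[[T]].
\]

A \emph{parabolic tower} is a sequence of $\theta$-stable lattice chains $V_i^\bullet$ in the same spaces, such that $1\in V_1^0$ and $V_i^j$ maps into $V_{i+1}^j$ for all $j$. Set
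\[
A_i^j:=V_i^{j-(i-1)(r-1)}=\varpi^{i-1}V_i^{j+i-1}.
\]
We define a polynomial $G_\lambda$ in $X=(x_1,\ldots,x_r)$, homogeneous of degree $|\lambda|$, by
\[
\tau_\lambda(q,T)\,G_\lambda[X]:=\sum_{\text{parabolic towers}}\ \prod_i\Big(T^{[A_i^0:R_{\lambda_i}]}\prod_{j=1}^rx_j^{\dim A_i^j/A_i^{j-1}}\Big).
\]

Since $A_i^0\supset\varpi^{i-1}R_{\lambda_i}$, the right side is a Laurent series of order at least $-n(\lambda)$. The parabolic tower $V_i^j=\varpi^{-\lfloor j/r\rfloor}R_{\lambda_i}$ attains this bound, and no cancellation is possible. Thus
\begin{equation}\label{Glead}
\text{the lowest $T$-coefficient of $G_\lambda$ contains the monomial }x_r^{\lambda_1}x_{r-1}^{\lambda_2}\cdots.
\end{equation}

\begin{proposition}\label{euler}
We have $\Omega_C=\sum_\lambda c_\lambda(C)\,G_\lambda[X_1]\cdots G_\lambda[X_k]$, where
\[
c_\lambda(C)=T^{(1-g)(2n(\lambda)+|\lambda|)}\prod_{v}\tau_\lambda(q_v,T^{\deg v})
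\]
and the product is over all closed points of $C$.
\end{proposition}

\begin{proof}
We have $R\in\cT_0$, and $A\in\cT_{N'}$ implies $A\omega^{-1}\in\cT_{N'+\kappa}$. So Lemma~\ref{recursion} can be iterated $n$ times, starting from $R$. Each step raises the rank, so no further steps contribute. We find that $\Omega_C$ is the sum of $\prod_i\wt(A_i)$ over all finite sequences, possibly empty, of generically surjective maps to nonzero pairs
\[
R\to A_1,\qquad A_1\omega^{-1}\to A_2,\qquad A_2\omega^{-1}\to A_3,\qquad\ldots
\]

With $V_i=A_i\omega^{i-1}$, such a sequence becomes $R\to V_1\to V_2\to\cdots$. The generic fiber of $V_i$ is a quotient of $F[\theta]/\theta^n$, so it is canonically $F[\theta]/\theta^{\lambda_i}$, and $\lambda$ is a partition.

A bundle with a given generic fiber is determined by its local lattices. The sequence therefore amounts to a parabolic tower of shape $\lambda$ at each marked point and a tower at every other point, almost all of them equal to $(R_{\lambda_i})$.

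Finally, $\chi(A_i)$ is the sum of
\[
\chi\big((K_C^{1-i})^{\oplus\lambda_i}\big)=(1-g)(2i-1)\lambda_i
\]
and of the local relative lengths, weighted by $\deg v$. Since $\sum_i(2i-1)\lambda_i=2n(\lambda)+|\lambda|$, the formula follows.
\end{proof}

\subsection{The projective line}

The local factors $\tau_\lambda$ and $G_\lambda$ do not depend on the curve, so we can determine them on $\mathbb P^1$. Mark the points $0,\infty,1$, with alphabets $X$, $Y$ and $(\epsilon,0,\ldots,0,1)$, where $\epsilon^2=0$. This specialization allows only two structures at the point $1$: the trivial flag, or a single line.

\begin{lemma}\label{P1}
In this situation
\[
\sum_\bnu Z_\bnu(T)\,x^\bnu=\frac1M\Big(e_1[X]e_1[Y]+\epsilon\sum_{m\geq1}e_m[X]e_m[Y]\Big).
\]
\end{lemma}

\begin{proof}
By the Birkhoff decomposition, a bundle with flags at $0$ and $\infty$ is a direct sum of parabolic line bundles $L_a$. Say that $L_a$ has degree $d_a$ and that its flags jump at the steps $i_a$ and $j_a$. Then
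\[
\Hom(L_a,L_b)=H^0\big(\cO(d_b-d_a-[i_b>i_a]-[j_b>j_a])\big),
\]
where a bracket is $1$ if its condition holds and $0$ otherwise. If the flag at $1$ is trivial, the indecomposables are thus the line bundles.

Suppose instead that a line is given at $1$, and that the rank $m$ is greater than one. If the line has zero component in some $L_a$, the object decomposes. If $\Hom(L_a,L_b)\neq0$ for some $a\neq b$, then some such map is nonzero at $1$, and an automorphism reduces us to the previous case. If all these spaces vanish, the lines with all components nonzero form one orbit under the automorphism group. They give an object with only scalar endomorphisms.

It remains to list the sets $\{L_a\}$ with no maps between distinct members. The condition is
\[
d_b-d_a\leq[i_b>i_a]+[j_b>j_a]-1\qquad(a\neq b).
\]
Adding the inequalities for $(a,b)$ and $(b,a)$ shows that the $i_a$ are distinct, that the $j_a$ are distinct, and that equality holds. Number the summands so that $i_1<\cdots<i_m$. The condition becomes $d_b-d_a=[j_b>j_a]$ for $a<b$.

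So the degrees are $e,\ldots,e,e+1,\ldots,e+1$, where the second block may be empty. The $j_a$ decrease along each block, and those in the second block are the largest. Given the sets $\{i_a\}$ and $\{j_a\}$ and the total degree, there is exactly one solution.

In all cases the underlying bundle has $h^0=\max(\chi,0)$. Each type that occurs therefore contributes $\sum_{\chi\geq1}\frac{q^\chi-1}{q-1}T^\chi=1/M$.
\end{proof}

\begin{proposition}\label{local}
For $|\lambda|\leq n$, under \eqref{spec},
\[
G_\lambda=\Ht_{\lambda'},\qquad\tau_\lambda(q,T)=\prod_{s\in\lambda'}\big(1-q^{l(s)}T^{h(s)}\big)^{-1}.
\]
\end{proposition}

\begin{proof}
Fix $m\leq n$, and let $\lambda$ and $\nu$ run over the partitions of $m$. Write $c_\lambda=c_\lambda(\mathbb P^1)$, which is nonzero, and $G_\lambda[\epsilon,0,\ldots,0,1]=a_\lambda+\epsilon b_\lambda$.

Lemmas~\ref{KSlemma} and \ref{P1} compute $\Omega_{\mathbb P^1}$ with two or three marked points. Comparing the result with Proposition~\ref{euler}, \eqref{cauchy} and \eqref{pants} gives
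\begin{align*}
\sum_\lambda c_\lambda\,G_\lambda\otimes G_\lambda=\sum_\lambda c_\lambda a_\lambda\,G_\lambda\otimes G_\lambda&=\sum_\nu\cH^0_\nu\,\Ht_\nu\otimes\Ht_\nu,\\
\sum_\lambda c_\lambda b_\lambda\,G_\lambda\otimes G_\lambda&=\sum_\nu\cH^0_\nu B_\nu\,\Ht_\nu\otimes\Ht_\nu.
\end{align*}

By \eqref{cauchy}, the tensor in the first line is nondegenerate on the space of symmetric polynomials of degree $m$. Since $r\geq m$, the dimension of this space is the number of partitions of $m$. Hence the $G_\lambda$ are symmetric and form a basis, as do the $\Ht_\nu$, and $a_\lambda=1$.

Let $\Delta$ be the operator with $\Delta\Ht_\nu=B_\nu\Ht_\nu$. The second line is obtained from the first by applying $\Delta\otimes1$, so $\Delta G_\lambda=b_\lambda G_\lambda$. The $B_\nu$ are distinct and $a_\lambda=1$. There is therefore a bijection $\lambda\mapsto\nu(\lambda)$ such that
\[
G_\lambda=\Ht_{\nu(\lambda)},\qquad c_\lambda=\cH^0_{\nu(\lambda)}.
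\]

By \eqref{lead} and \eqref{Glead}, the Schur function $s_{\nu(\lambda)'}$ contains the monomial $x^\lambda$. So $\lambda\leq\nu(\lambda)'$ in the dominance order, for every $\lambda$. A permutation of a finite poset that moves every element weakly upward is the identity. Thus $\nu(\lambda)=\lambda'$.

Now let $\rho(q,T)\in1+T\Z[[T]]$ be the quotient of $\tau_\lambda(q,T)$ by its asserted value. By \eqref{hook}, the equality $c_\lambda=\cH^0_{\lambda'}$ says that
\[
\prod_{v\in|\mathbb P^1|}\rho(q_v,T^{\deg v})=1
\]
for every prime power $q$. If some $\rho(q,T)-1$ is nonzero, choose $q$ so that its order $e$ in $T$ is minimal. The coefficient of $T^e$ in the product is then $q+1$ times that of $\rho(q,T)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{BN}]
Propositions~\ref{euler} and \ref{local}, together with \eqref{hook}, show that $\Omega_C$ is the specialization \eqref{spec} of $\Omega$. This holds over every finite extension of $\F_q$. Replacing $(\F_q,T)$ by $(\F_{q^m},T^m)$ replaces the values of $u,z,w$ by their $m$-th powers.

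Compare Lemma~\ref{KSlemma} with $\log\Omega=\sum_m\psi_m(\Log\Omega)/m$. By induction on the rank, over all these fields at once, $Z_\bnu(T)$ is the coefficient of $x^\bnu$ in $\Log\Omega$. For $\bnu=\bmu$ this coefficient is $\HH_\bmu/M$.
\end{proof}

\begin{remark}
Take $g=1$, $k=1$ and $\mu^1=(n)$. By Atiyah's classification there are $|C(\F_q)|$ absolutely indecomposable bundles of rank $n$ in each degree. They have $h^0=\max(\chi,0)$, except for one of degree zero with $h^0=1$. So $Z_\bmu=\zeta_C$, in agreement with the genus one identity $\HH_{(n)}=(z-uw)(z-u^{-1}w)$ of \cite{CRV}.
\end{remark}

\section{Cusp forms and Rankin--Selberg integrals}

\subsection{Cusp forms}

Let $\A$ be the ring of adeles of $F$. Put $J=\prod_vJ_v$, where $J_v=\GL_n(O_v)$ at unmarked points and $J_{v_i}\subset\GL_n(O_{v_i})$ is the stabilizer of a coordinate flag of type $\mu^i$ modulo $\varpi$. Let $\eta$ be the character of $J$ given by $\eta_{ij}\circ\det$ on the $j$-th diagonal block at $v_i$.

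To $\gamma\in\GL_n(\A)$ we attach the parabolic bundle $E_\gamma$ whose generic fiber is the space $F^n$ of row vectors, and whose lattices are the standard ones multiplied by $\gamma_v^{-1}$. This identifies $\GL_n(F)\backslash\GL_n(\A)/J$ with the set of parabolic bundles of type $\bmu$. If $\Phi$ is the characteristic function of $\prod_vO_v^n$ and $T=q^{-s}$, then
\begin{equation}\label{theta}
q^{h^0(E_\gamma)}-1=\sum_{0\neq\xi\in F^n}\Phi(\xi\gamma),\qquad|\det\gamma|^s=T^{\chi(E_\gamma)-n(1-g)}.
\end{equation}

Let $\cA$ be the space of functions on $\GL_n(F)\backslash\GL_n(\A)$ that transform by $\eta$ under $J$. Let $\cA_e$ be the subspace supported where $\chi(E_\gamma)=e$. The next lemma is Arinkin's observation, recorded in \cite{De2}.

\begin{lemma}\label{arinkin}
The double coset of $\gamma$ supports a nonzero element of $\cA$ if and only if $E_\gamma$ is absolutely indecomposable. Every element of $\cA$ is cuspidal.
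\end{lemma}

\begin{proof}
The condition is that $\eta$ be trivial on $\Aut E_\gamma$. If $E_\gamma$ is absolutely indecomposable, this group is the product of $\F_q^\times$ and a group of unipotent elements, and $\eta$ is trivial on both.

If $E_\gamma$ has a proper nonzero summand, genericity shows that $\eta$ is nontrivial on the scalars of that summand. In the remaining case $\End E_\gamma$ contains a field $\F_{q^m}$ with $m>1$. On its multiplicative group, $\eta$ is the composite of the norm with $\prod\eta_{ij}^{\mu^i_j/m}$, and this is again nontrivial.

Let $f_P$ be the constant term of $f\in\cA$ along a standard parabolic subgroup $P$ with blocks $n'$ and $n-n'$, where $0<n'<n$. It is determined by its values at the elements $mw$, with $m$ in the adelic Levi subgroup and $w$ a collection of permutation matrices at the marked points. For $t=\diag(c1_{n'},1_{n-n'})$ with $c\in\F_q^\times$, we have
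\[
f_P(mw)=f_P(tmw)=\eta(w^{-1}tw)f_P(mw).
\]
By genericity $\eta(w^{-1}tw)\neq1$ for some $c$, so $f_P=0$.
\end{proof}

We use the Langlands correspondence of L.~Lafforgue \cite[Th\'eor\`eme VI.9, Corollaire VII.5]{La}. It is a bijection between cuspidal representations of $\GL_n(\A)$ with central character of finite order and irreducible $\ell$-adic Galois representations of rank $n$ with determinant of finite order. It is compatible with the local correspondence at every place, and the Galois representations in question are pure of weight zero \cite[Th\'eor\`eme VII.6]{La}.

The local monodromies of a tame rank one local system on $\bar U$ have product $1$. Applying this to determinants of subobjects, genericity shows that every local system with our monodromy is irreducible. So each $\sigma\in\cL$ extends to a representation of the Weil group, uniquely up to a twist by a character $c^{\deg}$. By Schur's lemma no nontrivial such twist fixes it.

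Irreducibility and the Euler--Poincar\'e formula give $\dim H^1_\sigma=d$, and the $L$-function of $\iota_*\End\sigma$ is $P_\sigma(T)/((1-T)(1-qT))$. The space $H^1_\sigma$ is pure of weight one \cite{De1}, and Poincar\'e duality gives it a symplectic form which $\Fr$ multiplies by $q$. In particular
\begin{equation}\label{fe}
P_\sigma(1)>0,\qquad P_\sigma(1/q)=q^{-d/2}P_\sigma(1).
\end{equation}

\begin{lemma}\label{basis}
There are functions $f_\sigma\in\cA$, indexed by $\sigma\in\cL$, with the following properties.
\begin{enumerate}
\item The function $f_\sigma$ is a pure tensor in a unitary cuspidal representation $\pi$ that corresponds to $\sigma$. Each $\pi_v$ is a full principal series, and
\[
L(s,\pi\times\tilde\pi)=\frac{P_\sigma(T)}{(1-T)(1-qT)}.
\]
\item For each $e$, the components $f_{\sigma,e}\in\cA_e$ form an orthogonal basis of $\cA_e$. The norm of $f_{\sigma,e}$ does not depend on $e$.
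\end{enumerate}
\end{lemma}

\begin{proof}
Let $v=v_i$, and let $\pi_v$ be irreducible with a nonzero $(J_v,\eta)$-eigenvector. This is also an eigenvector for an Iwahori subgroup. So the cuspidal support of $\pi_v$ consists of characters extending the $\eta_{ij}$, with multiplicities $\mu^i_j$ \cite{BK}.

As the $\eta_{ij}$ are distinct, any irreducible representation with such a support is induced from irreducible representations $\pi_j$ of $\GL_{\mu^i_j}(F_v)$, where $\pi_j$ is supported on extensions of $\eta_{ij}$ \cite{Ze}. Mackey's formula identifies its $(J_v,\eta)$-eigenspace with the tensor product of the $\eta_{ij}\circ\det$-eigenspaces of $\GL_{\mu^i_j}(O_v)$ in the $\pi_j$. The eigenspace is thus a line if every $\pi_j$ is a twist of a spherical representation, and is zero otherwise.

In terms of parameters, the first case occurs exactly when inertia acts by $\bigoplus_j\eta_{ij}^{\oplus\mu^i_j}$, with no monodromy operator. If $\pi_v$ has a Whittaker model, it is then a full principal series.

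It follows that $\cL$ is in bijection with the classes, under twisting by $c^{\deg}$, of the cuspidal $\pi$ that meet $\cA$ nontrivially. Each such $\pi$ meets $\cA$ in a line, spanned by a pure tensor. The local factors of $L(s,\pi\times\tilde\pi)$ are products of abelian ones \cite{JPSS}, and they agree with those of $\iota_*\End\sigma$.

Let $a$ be a central idele which raises $\chi$ by $n$. The $a$-invariant functions in $\cA$ form a finite-dimensional space of cusp forms, isomorphic to $\cA_0\oplus\cdots\oplus\cA_{n-1}$. In each class choose $\pi$ on which $a$ acts trivially, and let $f_\sigma$ span $\pi\cap\cA$. The other members of the class with trivial action of $a$ are its $n$ distinct twists by $n$-th roots of unity.

By multiplicity one, the functions $\gamma\mapsto c^{\chi(E_\gamma)}f_\sigma(\gamma)$, for $c^n=1$ and $\sigma\in\cL$, are an orthogonal basis of the $a$-invariants. For fixed $\sigma$ they have equal norms. Fourier inversion on $\Z/n$ gives the second assertion.
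\end{proof}

\subsection{The local integral}

Fix a place $v$, and write $F_v,O,q$ for its field, ring of integers and residue cardinality. Let $\mu$ be the partition at $v$, with $\mu=(n)$ if $v$ is unmarked. Let $\mathrm N$ be the upper unipotent subgroup, $e_n=(0,\ldots,0,1)$, and $\psi$ a nontrivial additive character.

\begin{proposition}\label{monomial}
Let $\pi$ be as in Lemma~\ref{basis}, and let $W\neq0$ be the $(J_v,\eta)$-eigenvector in the $\psi$-Whittaker model of $\pi_v$. Then
\[
\Psi(T):=\int_{\mathrm N(F_v)\backslash\GL_n(F_v)}|W(\gamma)|^2\,1_{O^n}(e_n\gamma)\,|\det\gamma|^s\,d\gamma
\]
is $L(s,\pi_v\times\tilde\pi_v)$ times a nonzero monomial in $T=q^{-s}$.
\end{proposition}

\begin{proof}
Changing $\psi$ translates $W$ on the left by a matrix $\diag(b^{n-1},\ldots,b,1)$, which multiplies $\Psi$ by a monomial. So we may assume that $\psi$ is trivial on $O$ and not on $\varpi^{-1}O$. The integrand is nonnegative for real $s$ and not identically zero, so $\Psi\neq0$. Put $\mathfrak f=n^2-\sum_j\mu_j^2$. We first show that $\Psi$ has order at least $-\mathfrak f/2$ in $T$.

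Every double coset in $\mathrm N(F_v)\backslash\GL_n(F_v)/J_v$ contains an element $\gamma=\diag(\varpi^{m_1},\ldots,\varpi^{m_n})w$, with $w$ a permutation matrix. There is a coloring $c$ of $\{1,\ldots,n\}$ by integers, with color classes of sizes $\mu_j$, such that
\[
wJ_vw^{-1}=\{y\in\GL_n(O):y_{ab}\in\varpi O\text{ whenever }c(a)>c(b)\}.
\]
The character $\eta$ is trivial on elementary matrices. Using those in position $(a,a+1)$, we see that the integrand vanishes at $\gamma$ unless
\[
m_a-m_{a+1}\geq-[c(a)>c(a+1)]\quad(1\leq a<n),\qquad m_n\geq0.
\]

The integers $b_a=m_a+n-a$ are then nonnegative and weakly decreasing, and $b_a=b_{a+1}$ is possible only if $c(a)>c(a+1)$. So indices of the same color have distinct $b_a$. This gives
\[
\sum_am_a\geq\sum_j\binom{\mu_j}2-\binom n2=-\frac{\mathfrak f}2,
\]
as claimed. The same argument applies to the integral $\tilde\Psi$ formed from $\tilde W(\gamma)=W(w_0\,{}^t\gamma^{-1})$, where $w_0$ is the longest permutation. Indeed $\tilde W$ is an eigenvector for the transpose of $J_v$, a group of the same form.

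The conjugate $\overline W$ is a $\bar\psi$-Whittaker function for $\tilde\pi_v$, and $1_{O^n}$ is its own Fourier transform. By \cite[Theorem 2.7]{JPSS}, the quotients $\rho$ and $\tilde\rho$ of $\Psi$ and $\tilde\Psi$ by $L(s,\pi_v\times\tilde\pi_v)$ are Laurent polynomials in $T$, and
\[
\tilde\rho\big(1/(qT)\big)=\pm\,\varepsilon(s,\pi_v\times\tilde\pi_v,\psi)\,\rho(T).
\]

If $\pi_v$ is induced from characters $\xi_1,\ldots,\xi_n$, then the $\varepsilon$-factor is the product of those of the $\xi_a/\xi_b$ \cite{JPSS}. Exactly $\mathfrak f$ of these characters are ramified, each with conductor one. So the $\varepsilon$-factor is a constant times $T^{\mathfrak f}$.

Both $\rho$ and $\tilde\rho$ have order at least $-\mathfrak f/2$. The bound for $\tilde\rho$ shows that $\rho$ has degree at most $-\mathfrak f/2$. Hence $\rho$ is a monomial.
\end{proof}

\section{Proof of the main identity}\label{sec:proof}

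\subsection{Proof of Theorem~\ref{main}}

Consider the operator of multiplication by $q^{h^0(E_\gamma)}-1$ on $\cA_e$. We compute its trace first in the basis of double cosets given by Lemma~\ref{arinkin}, and then in the basis of Lemma~\ref{basis}. Summing over $e$ gives
\begin{equation}\label{trace}
(q-1)Z_\bmu(T)=\sum_{\sigma\in\cL}I_\sigma(T),\qquad
I_\sigma(T):=\sum_e\frac{\langle(q^{h^0}-1)f_{\sigma,e},f_{\sigma,e}\rangle}{\langle f_{\sigma,e},f_{\sigma,e}\rangle}\,T^e.
\end{equation}

The denominators do not depend on $e$. By \eqref{theta}, for $\operatorname{Re}s$ large, $I_\sigma$ is a monomial in $T$ times
\[
\int_{\GL_n(F)\backslash\GL_n(\A)}|f_\sigma(\gamma)|^2\sum_{\xi\neq0}\Phi(\xi\gamma)\,|\det\gamma|^s\,d\gamma.
\]
This is the Rankin--Selberg integral of $f_\sigma$ and $\overline{f_\sigma}$. Up to a constant it unfolds to the product over all places of the integrals in Proposition~\ref{monomial}, and almost all of these equal the local $L$-factor \cite{JS}. Therefore
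\[
I_\sigma(T)=c\,T^m\frac{P_\sigma(T)}{(1-T)(1-qT)}
\]
for some $c\neq0$ and $m\in\Z$.

Riemann--Roch determines $c$ and $m$. For $e\gg0$ we have $h^0=e$ on the support of $\cA_e$, and for $e\ll0$ we have $h^0=0$ there (\S\ref{sec:par}). So
\[
I_\sigma(T)-\frac1{1-qT}+\frac1{1-T}
\]
is a Laurent polynomial. Comparing residues at $T=1$ gives $c=(q-1)/P_\sigma(1)$. Comparing residues at $T=1/q$, and using \eqref{fe}, gives $q^{1-m-d/2}=1$. Now \eqref{trace} reads
\[
Z_\bmu(T)=\frac{T^{1-d/2}}{(1-T)(1-qT)}\sum_{\sigma\in\cL}\frac{P_\sigma(T)}{P_\sigma(1)}.
\]
Together with Theorem~\ref{BN}, this is \eqref{maineq}.\qed

\subsection{Proof of the corollaries}

In our variables, Mellit's integrality theorem \cite{Me1} states that
\begin{equation}\label{integral}
\HH_\bmu\in\Z\big[z^2,w^2,(u_i/zw)^{\pm1}\big].
\end{equation}

\begin{proof}[Proof of Corollary~\ref{lefschetz}]
Under \eqref{spec}, the generators in \eqref{integral} become $T^{-1}$, $qT$ and $(\alpha_i/q)^{\pm1}$. Apply Theorem~\ref{main} over $\F_{q^m}$, with the characters $\eta_{ij}$ composed with the norm. These are still generic and define the same monodromy. Then take the coefficient of $(-T)^p$.
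\end{proof}

Let $P=\prod_i(z-u_iw)(z-u_i^{-1}w)$, so that $T^gP=P_C(T)$ under \eqref{spec}.

\begin{lemma}\label{top}
If $g\geq2$, then $Q:=\HH_\bmu/P$ is a polynomial in $z,w$ over $\Z[u_i^{\pm1}]$. Its monomials have even total degree, and its part of highest degree is $z^D+z^{D-2}w^2+\cdots+w^D$.
\end{lemma}

\begin{proof}
The denominators in the definition of $\HH_\bmu$ are prime to $z$ and $w$. So \eqref{integral} shows that $\HH_\bmu$ is a polynomial in $z,w$, with monomials of even degree. Every nonempty partition has a cell with $a=l=0$. Hence $\HH_\bmu$ vanishes on $z=u_i^{\pm1}w$ and is divisible by $P$. The case $n=1$ is trivial, so let $n\geq2$.

We estimate total degrees in $z,w$. For $|\lambda|=m\geq1$,
\[
\deg\cH_\lambda=\sum_{s\in\lambda}\Big((2g-2)\big(2\max(a(s),l(s))+1\big)-2[a(s)=l(s)]\Big)\leq(2g-2)m^2-2.
\]
Here we used that $\sum(a+l)$ counts the pairs of cells in a common row or column. Equality requires $\lambda$ to be a single row or column.

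The coefficient of $x^\nu$ in $\Ht_\lambda$ has degree at most $m^2-\sum\nu_j^2$. Indeed, by \cite{HHL} it is the sum of $z^{2\,\mathrm{inv}}w^{2\,\mathrm{maj}}$ over fillings of $\lambda$ with content $\nu$. The statistic $\mathrm{inv}$ is at most the number of pairs of unequal entries in different columns. The statistic $\mathrm{maj}$ is the sum of the major indices of the columns. By MacMahon's theorem it is at most the number of pairs of unequal entries in a common column.

So the coefficient of $x^\bnu$ in $\Omega$, for $\bnu$ of rank $m$, has degree at most $\delta(\bnu)-2$, where
\[
\delta(\bnu)=(2g-2+k)m^2-\sum_{i,j}(\nu^i_j)^2.
\]
The function $\delta$ is superadditive, and $\psi_b$ multiplies degrees by $b$. The nonlinear terms of $\Log\Omega$ therefore contribute degree at most $\delta(\bmu)-4$ to the coefficient of $x^\bmu$.

Since $\deg M=4$ and $d=\delta(\bmu)+2$, we get $\deg\HH_\bmu\leq d$, and only $\lambda=(n)$ and $\lambda=(1^n)$ contribute in degree $d$. The coefficients of $\Ht_{(n)}$ are Gaussian multinomials in $z^2$. So the contribution of $(n)$ has leading form $P\,z^{D+2}/(z^2-w^2)$. That of $(1^n)$ is obtained by exchanging $z$ and $w$. Their sum is $P\,(z^{D+2}-w^{D+2})/(z^2-w^2)$.
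\end{proof}

\begin{proof}[Proof of Corollary~\ref{moment}]
Divide \eqref{maineq} by $P_C(T)$ and put $T=y/\sqrt q$. The right side becomes $T^{D/2}Q$. A monomial $z^aw^b$ of $Q$ with $a+b=D-2j$ contributes a multiple of $y^{b+j}q^{-j/2}$. Since $|u_i|=1$, Lemma~\ref{top} gives
\[
\sum_{\sigma\in\cL}\frac{\det(1-y\Theta_\sigma)}{P_\sigma(1)}=1+y^2+\cdots+y^D+O(q^{-1/2}),
\]
with an error term that vanishes at $y=0$. Setting $y=0$ proves that $\sum_\sigma P_\sigma(1)^{-1}=1$.

By purity, $P_\sigma(1)=q^{d/2}(1+O(q^{-1/2}))$. So the weights $P_\sigma(1)^{-1}$ are all equal to $|\cL|^{-1}(1+O(q^{-1/2}))$, and the same asymptotic formula holds for the unweighted mean.

The main term is the Haar average over $\mathrm{USp}(D)$. This is because the $p$-th exterior power of the standard representation has a line of invariants for even $p\leq D$, and none for odd $p$. The last assertions follow by taking $y=1$ and using $0\leq\det(1-\Theta_\sigma)\leq2^D$.
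\end{proof}

\end{document}
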